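\documentclass[12pt]{amsart}
\usepackage{geometry}
\usepackage{amssymb,amsmath,amsthm}

\DeclareMathOperator{\prt}{par}
\DeclareMathOperator{\Chi}{Chi}
\DeclareMathOperator{\capac}{cap}
\newcommand{\eps}{\varepsilon}
\def\RR{\mathbb R}
\def\ZZ{\mathbb Z}
\def\CC{\mathbb C}
\def\KK{\mathbb K}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Hyperinvariant subspaces of weighted shifts]{Hyperinvariant subspaces of weighted shifts on directed trees}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Weighted shift operator, directed tree, hyperinvariant subspace, translation invariant subspace, band-limited sequence, capacity}
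\subjclass[2020]{Primary 47A15, 47B37; Secondary 47A16, 43A15, 46B45}

\begin{document}

\begin{abstract}
We prove that every weighted shift on a directed tree with more than one vertex has a non-trivial closed hyperinvariant subspace. The underlying space may be $\ell^p$, $c_0$, or any real or complex Banach sequence space in which the unit sequences form a basis. The essential case is that of an invertible bilateral shift, where the result answers a question of Shields from 1974: whenever translation is an invertible operator on a weighted space $\ell^p(\ZZ,\mu)$, this space has a non-trivial closed translation invariant subspace. No regularity or symmetry of the weight is required. The proof rests on a capacity for band-limited sequences. We also show that a bilateral shift whose weights are bounded below by a multiple of $(1+|k|)^{-a}$, $a<1$, is never unicellular. In an appendix we obtain translation invariant subspaces in weighted $L^p$-spaces over locally compact groups.
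\end{abstract}

\maketitle

\section{Introduction}\label{s-intro}

Weighted shifts are among the few operators whose orbits can be written down explicitly. For this reason they have long served as models both in the study of invariant subspaces \cite{Shi74} and in linear dynamics \cite{Sal95}, \cite{BM09}. Jab{\l}o\'nski, Jung and Stochel \cite{JJS12} widened the class by letting the shifts act on directed trees, and Mart\'inez-Avenda\~no \cite{Mar17} began to investigate the dynamics of these operators.

Grosse-Erdmann and Papathanasiou then determined which weighted backward shifts on a tree are hypercyclic \cite{GrPa21} and which are chaotic \cite{GrPa23}. They show that a chaotic shift has non-zero fixed points, and that the existence of such points is decided by a capacity. The fixed points form a closed subspace that is \emph{hyperinvariant}, that is, invariant under every operator that commutes with the shift. One is led to ask what remains when the capacity vanishes. Can a weighted shift be so transitive that its commutant maps every non-zero vector onto a dense set?

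The question is easy on every tree except $\ZZ$, and on $\ZZ$ it is easy for shifts that are not invertible. What is left is an old problem, recorded in the survey of Shields \cite{Shi74}: does every invertible bilateral weighted shift have a non-trivial closed hyperinvariant subspace? In an equivalent form it asks whether each space $\ell^2(\ZZ,\mu)$ on which translation is an invertible operator has a non-trivial closed subspace that is invariant under all translations.

Positive answers have been found under a variety of hypotheses. The theorem of Wermer \cite{Wer52} applies when the powers of the shift have non-quasianalytic growth; further growth conditions are due to Gellar and Herrero \cite{GeHe74} and Atzmon \cite{Atz84}. Domar \cite{Dom97} treated weights for which $\log\mu$ is odd and sufficiently regular, and Atzmon \cite{Atz00} treated all even weights. For classes of weights that behave very differently on the two half-lines we refer to Esterle \cite{Est97} and Esterle and Volberg \cite{EsVo02}. Each of these results restricts the growth, the symmetry or the regularity of $\mu$, and as far as we know the general problem has remained open. The analogous problem for Bishop operators is the subject of the recent paper \cite{GaMo26}.

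In this paper we solve the problem for all weights. More generally, we show that \emph{every weighted shift on a directed tree with more than one vertex has a non-trivial closed hyperinvariant subspace}, on very general Banach sequence spaces and over either scalar field; see Theorem \ref{t-main} and Corollary \ref{c-shields}.

We have to find non-zero sequences $f\in\ell^2(\ZZ,\mu)$ and $g\in\ell^2(\ZZ,1/\mu)$ such that $g$ annihilates all translates of $f$. If $\mu$ is bounded above and below, any two sequences whose Fourier transforms live on complementary arcs will do. It is tempting to truncate a general weight and pass to a limit, but the limits may be zero, and they need no longer annihilate each other. We prevent the first by choosing the arcs, anew for each truncation, so that they have the same capacity on a fixed finite set. This leaves enough room to give both sequences some prescribed zeros. Dividing out these zeros preserves the arcs and produces extra decay, which prevents the second.

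Several ingredients have a history. Sequences with disjoint spectra, obtained from entire functions, underlie the work of Domar \cite{Dom97}. That zeros can be divided out is a familiar property of the Paley--Wiener spaces, see \cite{deB68}. Choosing a member of a chain of subspaces so as to keep a weak limit away from $0$ and $I$ is an idea of Aronszajn and Smith \cite{ArSm54}, see also \cite{ArFe68}; there, compactness of the operator justifies the limit, and here the division takes its place. Our capacity is modelled on the one in \cite[Section 12]{GrPa23}.

Section \ref{s-notation} fixes the terminology, and Section \ref{s-reduction} disposes of the elementary cases. In Section \ref{s-capacity} we introduce the capacity and derive an estimate for bounded weights that does not depend on the weight. Section \ref{s-pairs} contains the passage to general weights, and Section \ref{s-main} the main results. In Section \ref{s-particular} we apply the method to non-invertible shifts, and we observe that the main theorem fails on Fr\'echet spaces. An appendix deals with translations on groups.

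\section{Definitions and notation}\label{s-notation}

Our terminology is that of \cite{GrPa23}. The scalar field is $\KK=\RR$ or $\CC$.

\subsection{Trees}
By a \emph{tree} $V$ we mean a countable connected directed graph without cycles in which no vertex has more than one parent. We write $\prt(v)$ for the parent of $v$ and $\Chi(v)$ for the set of its children. A vertex without a parent is a \emph{root}, and one without children is a \emph{leaf}. The integers form a tree with $\prt(k)=k-1$.

\subsection{Sequence spaces}
A \emph{Banach sequence space} over $V$ is a subspace $X$ of $\KK^V$ with a complete norm for which the functionals $e_v^*:f\mapsto f(v)$ are continuous. Let $e_v$ be the indicator of $\{v\}$. We shall mostly assume that
\begin{equation}\tag{C}
e_v\in X\ \text{ for all } v\in V,\quad\text{and}\quad \sup_{v\in V}\|e_v\|\,\|e_v^*\|<\infty .
\end{equation}
This holds whenever the $e_v$, in some order, form a basis of $X$; the basis need not be unconditional.

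A \emph{weight} is a family $\mu=(\mu_v)_{v\in V}$ of non-zero scalars. Products of sequences are taken pointwise, and $X_\mu=\{f: f\mu\in X\}$ is normed by $\|f\mu\|$. In this way we obtain the spaces $\ell^p(V,\mu)$, $1\le p\le\infty$, and $c_0(V,\mu)$, all of which satisfy (C).

\subsection{Weighted backward shift operators}
The \emph{weighted backward shift} with weight $\lambda$ is given by
\[
(B_\lambda f)(v)=\sum_{u\in\Chi(v)}\lambda_uf(u),\quad v\in V .
\]
We call it an \emph{operator on} $X$ if, for all $f\in X$, these series converge unconditionally and define an element of $X$. It is then bounded. For $\lambda=1$ we write $B$. On $\ZZ$ we thus have $(Bf)(k)=f(k+1)$ and $Be_k=e_{k-1}$.

If $\lambda_k=\mu_{k-1}/\mu_k$ for all $k\in\ZZ$, then $f\mapsto f\mu$ conjugates $B$ on $X_\mu$ to $B_\lambda$ on $X$. The numbers $\|e_k\|\,\|e_k^*\|$ are the same in both spaces. On $\ZZ$ it is therefore enough to study the unweighted shift.

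\subsection{Invariant subspaces}
A subspace of $X$ is \emph{non-trivial} if it differs from $\{0\}$ and $X$. The \emph{commutant} $\{T\}'$ of an operator $T$ consists of the bounded operators that commute with $T$, and a subspace is \emph{hyperinvariant} for $T$ if it is invariant under $\{T\}'$. The kernel of $T$ and the closure of its range are examples. Moreover, suppose that there are non-zero $x\in X$ and $x^*\in X^*$ with
\begin{equation}\label{eq-crit}
x^*(Ax)=0\quad\text{for all } A\in\{T\}'.
\end{equation}
Then the closure of $\{Ax:A\in\{T\}'\}$ is a non-trivial closed hyperinvariant subspace for $T$.

\section{The exceptional position of the tree $\ZZ$}\label{s-reduction}

The results of this section are elementary, and for the classical shifts they are well known \cite{Shi74}. They serve to locate the difficulty.

\begin{proposition}\label{p-trees}
Let $V$ be a tree with at least two vertices that is not isomorphic to $\ZZ$. Let $X$ be a Banach sequence space over $V$ that contains all $e_v$, and let $B_\lambda$ be an operator on $X$. Then $B_\lambda$ has a non-trivial closed hyperinvariant subspace.
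\end{proposition}

\begin{proof}
Some vertex has a parent, so $B_\lambda\ne0$. If $v$ is a root, then $e_v\in\ker B_\lambda$. If $u_1\neq u_2$ have the same parent, then $\lambda_{u_2}e_{u_1}-\lambda_{u_1}e_{u_2}\in\ker B_\lambda$. If $v$ is a leaf, then the closure of the range of $B_\lambda$ lies in $\ker e_v^*$. In each case we have found a subspace as required. If none of the cases occurs, every vertex has exactly one parent and one child, and $V$ is isomorphic to $\ZZ$.
\end{proof}

We turn to $\ZZ$, where the commutant consists of convolutions.

\begin{lemma}\label{l-toeplitz}
Let $X$ be a Banach sequence space over $\ZZ$ that contains all $e_k$, and let $B$ be an operator on $X$. For each $A\in\{B\}'$ there are scalars $c_n$, $n\in\ZZ$, such that
\[
e_j^*(Ae_k)=c_{k-j},\quad j,k\in\ZZ .
\]
\end{lemma}

\begin{proof}
We have $e_j^*(Ae_k)=e_j^*(ABe_{k+1})=e_j^*(BAe_{k+1})=e_{j+1}^*(Ae_{k+1})$.
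\end{proof}

\begin{proposition}\label{p-noninv}
Let $X$ be a Banach sequence space over $\ZZ$ that satisfies \emph{(C)}, and let $B$ be an operator on $X$. If $\inf_k\|e_{k-1}\|/\|e_k\|=0$, then $B$ has a non-trivial closed hyperinvariant subspace.
\end{proposition}

\begin{proof}
Let $A\in\{B\}'$, and let $M$ be the supremum in (C). By Lemma \ref{l-toeplitz} we have, for every $k$,
\[
|e_1^*(Ae_0)|=|e_k^*(Ae_{k-1})|\le M\|A\|\frac{\|e_{k-1}\|}{\|e_k\|}.
\]
Hence \eqref{eq-crit} holds with $x=e_0$ and $x^*=e_1^*$.
\end{proof}

For a chaotic shift the fixed points provide a non-trivial hyperinvariant subspace, see \cite[Theorem 3.5]{GrPa23}. In general, eigenvectors are of no help.

\begin{example}
Let $\mu$ be a positive even weight on $\ZZ$ with $\frac12\le\mu_{k-1}/\mu_k\le2$ for all $k$, $\liminf_{k\to\infty}\mu_k=0$ and $\limsup_{k\to\infty}\mu_k=\infty$. Then $B$ is invertible on $\ell^2(\ZZ,\mu)$, and it is hypercyclic by the theorem of Salas \cite{Sal95}. No sequence $(z^k)_k$, $z\ne0$, belongs to $\ell^2(\ZZ,\mu)$ or to $\ell^2(\ZZ,1/\mu)$. Thus neither $B$ nor its adjoint has an eigenvalue. This remains true if we change the weight on the negative half-line, as long as $\mu_k$ and $\mu_{-k}$ tend to $0$ along one common subsequence and to $\infty$ along another, and the bounds on $\mu_{k-1}/\mu_k$ are kept.
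\end{example}

\section{A capacity for band-limited sequences}\label{s-capacity}

\emph{In this section and the next, all sequences are real and all weights are positive.} We write $\ell^2$ for the real Hilbert space $\ell^2(\ZZ)$ and $\|\cdot\|_2$ for its norm.

\subsection{Band-limited sequences}
For $f\in\ell^2$ let $\widehat f(t)=\sum_kf(k)e^{ikt}$. For $0\le\theta\le\pi$ we set
\begin{align*}
L_\theta&=\{f\in\ell^2:\widehat f=0\text{ a.e.\ on }(\theta,2\pi-\theta)\},\\
L'_\theta&=\{f\in\ell^2:\widehat f=0\text{ a.e.\ on }(-\theta,\theta)\}.
\end{align*}
Both arcs are symmetric under $t\mapsto-t$ modulo $2\pi$, so restricting $\widehat f$ to either of them gives again the transform of a real sequence. By Parseval's identity, $L'_\theta$ is therefore the orthogonal complement of $L_\theta$. Both spaces are invariant under translations, whence
\begin{equation}\label{eq-orth}
\sum_{k\in\ZZ}f(k+n)g(k)=0,\quad f\in L_\theta,\ g\in L'_\theta,\ n\in\ZZ .
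\end{equation}

The reason for using arcs, rather than arbitrary complementary sets, is the following division property.

\begin{lemma}\label{l-division}
Let $0<\theta<\pi$, and let $L=L_\theta$ or $L=L'_\theta$. If $h\in L$ vanishes at $1,\ldots,m$, then there is some $u\in L$ such that
\[
h(k)=(k-1)(k-2)\cdots(k-m)\,u(k),\quad k\in\ZZ .
\]
\end{lemma}

\begin{proof}
Let $[\alpha,\beta]$ be $[-\theta,\theta]$ if $L=L_\theta$, and $[\theta,2\pi-\theta]$ if $L=L'_\theta$. Consider first some $h\in L$ with $h(0)=0$. The function $H(t)=\int_\alpha^t\widehat h(s)\,ds$ is absolutely continuous on $[\alpha,\beta]$, with $H(\alpha)=0$ and $H(\beta)=2\pi h(0)=0$. Integrating by parts we get
\[
h(k)=\frac1{2\pi}\int_\alpha^\beta\widehat h(t)e^{-ikt}\,dt=k\cdot\frac{i}{2\pi}\int_\alpha^\beta H(t)e^{-ikt}\,dt .
\]
Let $u(k)$ be the real part of the factor that multiplies $k$ on the right. Then $h(k)=ku(k)$ for all $k$, and $u\in L$ by the symmetry of the arc.

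By translation, any $h\in L$ with $h(j)=0$ can thus be written as $h(k)=(k-j)u(k)$ with $u\in L$. The zeros of $h$ other than $j$ are zeros of $u$, so we may apply this successively for $j=1,\ldots,m$.
\end{proof}

\subsection{The capacity}
We call a weight $\nu$ on $\ZZ$ \emph{tame} if $0<\inf_k\nu_k\le\sup_k\nu_k<\infty$. Multiplication by such a weight is an automorphism of $\ell^2$.

\begin{definition}
Let $L$ be a closed subspace of $\ell^2$, $\nu$ a tame weight and $W\subset\ZZ$ a finite set. The \emph{capacity} of $L$ on $W$ with respect to $\nu$ is
\[
\capac(L,W,\nu)=\sum_{k\in W}\sup\big\{|f(k)\nu_k|^2: f\in L,\ \|f\nu\|_2\le1\big\}.
\]
\end{definition}

Up to the factor $\nu_k^2$, each term is the extremal quantity of \cite[Subsection 12.3]{GrPa23}, with the flows on the tree replaced by the elements of $L$. If $P$ is the orthogonal projection of $\ell^2$ onto $\nu L=\{f\nu:f\in L\}$, then
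\begin{equation}\label{eq-cap}
\capac(L,W,\nu)=\sum_{k\in W}\|Pe_k\|_2^2 .
\end{equation}

\begin{lemma}\label{l-balance}
Let $\nu$ be a tame weight and $W\subset\ZZ$ a non-empty finite set. Then there is some $\theta\in(0,\pi)$ such that
\[
\capac(L_\theta,W,\nu)=\capac(L'_\theta,W,1/\nu)=\tfrac12|W| .
\]
\end{lemma}

\begin{proof}
Let $P_\theta$ be the orthogonal projection onto $\nu L_\theta$. The orthogonal complement of $\nu L_\theta$ is $\nu^{-1}L'_\theta$. By \eqref{eq-cap}, the two capacities therefore add up to $|W|$ for every $\theta$.

The spaces $L_\theta$ increase with $\theta$. For $\theta>0$, $L_\theta$ is the closure of $\bigcup_{t<\theta}L_t$, and for $\theta<\pi$ it equals $\bigcap_{t>\theta}L_t$. The same is then true of the spaces $\nu L_\theta$, so that $\theta\mapsto P_\theta$ is strongly continuous on $[0,\pi]$. Hence $\capac(L_\theta,W,\nu)$ is a continuous function of $\theta$. It takes the value $0$ at $\theta=0$ and the value $|W|$ at $\theta=\pi$, and the intermediate value theorem gives the result.
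\end{proof}

\subsection{An estimate that is independent of the weight}
We now fix an integer $m\ge1$ and put
\[
W=\{-m,\ldots,m\},\qquad q(k)=\max\big(1,|(k-1)(k-2)\cdots(k-m)|\big).
\]
Thus $q(k)=1$ for $1\le k\le m$, while $q(k)=|(k-1)\cdots(k-m)|$ for all other integers $k$. In particular, $q(k)$ is comparable to $(1+|k|)^m$.

The next lemma converts capacity into decay.

\begin{lemma}\label{l-decay}
Let $0<\theta<\pi$, let $L=L_\theta$ or $L=L'_\theta$, and let $\nu$ be a tame weight with $\capac(L,W,\nu)\ge m+\frac12$. Then there is some $f\in L$ such that
\[
\|fq\nu\|_2=1\quad\text{and}\quad\sum_{k\in W}|f(k)q(k)\nu_k|^2\ge\frac1{2m+2}.
\]
\end{lemma}

\begin{proof}
Let $P$ be the orthogonal projection onto $\nu L$, and $Q$ the one onto the subspace of all sequences in $\nu L$ that vanish at $1,\ldots,m$. Then $P-Q$ is an orthogonal projection of rank at most $m$, so $\sum_{k\in\ZZ}\|(P-Q)e_k\|_2^2\le m$. With \eqref{eq-cap} we obtain
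\[
\sum_{k\in W}\|Qe_k\|_2^2\ge\tfrac12 .
\]
Since $Qe_k=0$ for $1\le k\le m$, there is some $j\in\{-m,\ldots,0\}$ with $\|Qe_j\|_2^2\ge\frac1{2m+2}$. Define $h\in L$ by $h\nu=Qe_j/\|Qe_j\|_2$. Then
\[
h(1)=\cdots=h(m)=0,\qquad\|h\nu\|_2=1,\qquad|h(j)\nu_j|^2=\|Qe_j\|_2^2\ge\frac1{2m+2}.
\]

Let $u\in L$ be given by Lemma \ref{l-division}, so that $|u(k)|q(k)=|h(k)|$ for $k\notin\{1,\ldots,m\}$. We have no bound for $\sigma=\sum_{k=1}^m|u(k)\nu_k|^2$, but we need none, because the points $1,\ldots,m$ belong to $W$. Indeed,
\[
\|uq\nu\|_2^2=1+\sigma\quad\text{and}\quad\sum_{k\in W}|u(k)q(k)\nu_k|^2\ge\frac1{2m+2}+\sigma\ge\frac{1+\sigma}{2m+2}.
\]
Hence $f=u/\sqrt{1+\sigma}$ has the required properties.
\end{proof}

\begin{proposition}\label{p-tame}
For every tame weight $\nu$ there are $f,g\in\ell^2$ such that
\begin{gather}
\|fq\nu\|_2=\|gq/\nu\|_2=1,\label{eq-norm}\\
\sum_{k\in W}|f(k)q(k)\nu_k|^2\ge\frac1{2m+2},\qquad\sum_{k\in W}|g(k)q(k)/\nu_k|^2\ge\frac1{2m+2},\label{eq-mass}\\
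\sum_{k\in\ZZ}f(k+n)g(k)=0\quad\text{for all } n\in\ZZ .\label{eq-zero}
\end{gather}
\end{proposition}

\begin{proof}
Choose $\theta$ by Lemma \ref{l-balance}, and note that $\frac12|W|=m+\frac12$. Apply Lemma \ref{l-decay} to $L_\theta$ with the weight $\nu$ to obtain $f$, and to $L'_\theta$ with the weight $1/\nu$ to obtain $g$. Then \eqref{eq-zero} follows from \eqref{eq-orth}.
\end{proof}

\section{Annihilating pairs for general weights}\label{s-pairs}

We can now remove the tameness assumption. In the following theorem the case $a=0$ corresponds to invertible shifts; positive values of $a$ will only be used in Section \ref{s-particular}.

\begin{theorem}\label{t-pairs}
Let $\mu$ be a positive weight on $\ZZ$, and suppose that there are $a\ge0$ and $C\ge1$ such that
\begin{equation}\label{eq-ratio}
\frac1{C(1+|k|)^a}\le\frac{\mu_{k-1}}{\mu_k}\le C,\quad k\in\ZZ .
\end{equation}
Then, for every integer $m\ge1$, there are real sequences $f$ and $g$ with the following properties:
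\begin{enumerate}
\item[\rm(i)] neither $f$ nor $g$ vanishes identically on $\{-m,\ldots,m\}$;
\item[\rm(ii)] $\sum_k|f(k)\mu_k|^2(1+|k|)^{2m}<\infty$ and $\sum_k|g(k)/\mu_k|^2(1+|k|)^{2m}<\infty$;
\item[\rm(iii)] for every $n\ge0$, and for every $n<0$ with $a|n|<2m$, the series $\sum_kf(k+n)g(k)$ converges absolutely and has the sum $0$.
\end{enumerate}
If $a=0$, then \emph{(iii)} applies to all $n\in\ZZ$.
\end{theorem}

\begin{proof}
Let $W$ and $q$ be as in the previous section. For $N\ge m$ we define a tame weight by
\[
\mu^N_k=\begin{cases}\mu_{-N},&k<-N,\\ \mu_k,&|k|\le N,\\ \mu_N,&k>N.\end{cases}
\]
Each quotient $\mu^N_{k-1}/\mu^N_k$ equals $\mu_{k-1}/\mu_k$ or $1$. Hence $\mu^N$ satisfies \eqref{eq-ratio} with the same constants.

Let $f_N$ and $g_N$ be given by Proposition \ref{p-tame} for $\nu=\mu^N$. By \eqref{eq-norm}, $|f_N(k)|\le1/\mu_k$ and $|g_N(k)|\le\mu_k$ as soon as $N\ge|k|$. A diagonal argument yields a subsequence along which $f_N$ and $g_N$ converge pointwise, to $f$ and $g$, say. The set $W$ is finite and $\mu^N=\mu$ on it, so \eqref{eq-mass} passes to the limit and gives (i). By \eqref{eq-norm} and Fatou's lemma,
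\begin{equation}\label{eq-fatou}
\|fq\mu\|_2\le1\quad\text{and}\quad\|gq/\mu\|_2\le1,
\end{equation}
which gives (ii).

Now fix $n$ as in (iii), and set $b=0$ if $n\ge0$ and $b=a|n|$ if $n<0$. In both cases $b<2m$. Applying \eqref{eq-ratio} $|n|$ times we find a constant $C_n$, independent of $N$ and $k$, such that
\[
\frac{\mu^N_k}{\mu^N_{k+n}}\le C_n(1+|k|)^b,
\]
and the same bound holds for $\mu$. Since $q(k)q(k+n)$ is comparable to $(1+|k|)^{2m}$,
\[
\eps_K:=\sup_{|k|>K}\frac{C_n(1+|k|)^b}{q(k)q(k+n)}\to0\quad\text{as }K\to\infty .
\]
The Cauchy--Schwarz inequality and \eqref{eq-norm} show that, for all $N$,
\[
\sum_{|k|>K}|f_N(k+n)g_N(k)|\le\eps_K\sum_{k\in\ZZ}\big|f_N(k+n)q(k+n)\mu^N_{k+n}\big|\,\Big|\frac{g_N(k)q(k)}{\mu^N_k}\Big|\le\eps_K .
\]
By \eqref{eq-fatou} the same estimate holds for $f$ and $g$, so the series in (iii) converges absolutely. Moreover, \eqref{eq-zero} implies that
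\[
\Big|\sum_{|k|\le K}f_N(k+n)g_N(k)\Big|\le\eps_K .
\]
This sum is finite. Letting $N\to\infty$ along the subsequence, and then $K\to\infty$, we conclude that $\sum_kf(k+n)g(k)=0$.
\end{proof}

\begin{remark}
The arcs depend on $N$, and they may leave no trace in the limit. If $\mu_k=2^{|k|}$, for instance, then $\widehat f$ is real analytic and cannot vanish on any arc. The proof only claims that the relations \eqref{eq-zero} survive.
\end{remark}

\section{The existence of hyperinvariant subspaces}\label{s-main}

We start with the unweighted shift on $\ZZ$, for which we can afford a weaker hypothesis than (C).

\begin{theorem}\label{t-Z}
Let $X$ be a real or complex Banach sequence space over $\ZZ$ that contains all $e_k$, and let $B$ be an operator on $X$. Suppose that $\inf_k\|e_{k-1}\|/\|e_k\|>0$, as is the case if $B$ is invertible, and that there are $M>0$ and $s\ge0$ with
\[
\|e_k\|\,\|e_k^*\|\le M(1+|k|)^s,\quad k\in\ZZ .
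\]
Then $B$ has a non-trivial closed hyperinvariant subspace.
\end{theorem}

\begin{proof}
Put $\mu_k=\|e_k\|$. Since $\mu_{k-1}\le\|B\|\mu_k$, the weight $\mu$ satisfies \eqref{eq-ratio} with $a=0$. Let $f$ and $g$ be given by Theorem \ref{t-pairs} for an integer $m\ge s+1$. By (ii) and the Cauchy--Schwarz inequality,
\begin{equation}\label{eq-abs}
\sum_k|f(k)|\,\|e_k\|<\infty\quad\text{and}\quad\sum_j|g(j)|\,\|e_j^*\|\le M\sum_j\frac{|g(j)|}{\mu_j}(1+|j|)^s<\infty .
\end{equation}
Hence $x=\sum_kf(k)e_k\in X$ and $x^*=\sum_jg(j)e_j^*\in X^*$ are well defined, and both are non-zero by (i).

Let $A\in\{B\}'$, with coefficients $c_n$ as in Lemma \ref{l-toeplitz}. Since $|c_{k-j}|\le\|A\|\,\|e_j^*\|\,\|e_k\|$, it follows from \eqref{eq-abs} that the double series
\[
x^*(Ax)=\sum_{j,k}g(j)c_{k-j}f(k)
\]
converges absolutely. We may therefore sum it along the diagonals, and (iii) gives
\[
x^*(Ax)=\sum_{n\in\ZZ}c_n\sum_{j\in\ZZ}f(j+n)g(j)=0 .
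\]
Thus \eqref{eq-crit} holds.
\end{proof}

We arrive at the main result of the paper.

\begin{theorem}\label{t-main}
Let $V$ be a tree with at least two vertices and $\lambda$ a weight. Let $X$ be a real or complex Banach sequence space over $V$ that satisfies \emph{(C)}, and suppose that $B_\lambda$ is an operator on $X$. Then $B_\lambda$ has a non-trivial closed hyperinvariant subspace.
\end{theorem}

\begin{proof}
By Proposition \ref{p-trees} we may assume that $V=\ZZ$, and by conjugacy that $\lambda=1$. If $\inf_k\|e_{k-1}\|/\|e_k\|=0$, then Proposition \ref{p-noninv} applies. Otherwise Theorem \ref{t-Z} applies with $s=0$.
\end{proof}

\begin{remark}
The theorem also holds for the forward shifts of \cite{JJS12}, which are given by $(S_\lambda f)(v)=\lambda_vf(\prt(v))$, with the value $0$ at a root. A root $v$, or two vertices $u_1\ne u_2$ with the same parent, provide a non-zero functional $e_v^*$, or $\lambda_{u_2}e_{u_1}^*-\lambda_{u_1}e_{u_2}^*$, that annihilates the range. A leaf $v$ gives $S_\lambda e_v=0$. On $\ZZ$, the reflection $k\mapsto-k$ turns $S_\lambda$ into a backward shift.
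\end{remark}

Since the inverse of an operator lies in its commutant, we have in particular the answer to the question of Shields, in both of its forms.

\begin{corollary}\label{c-shields}
Let $X=\ell^p(\ZZ)$, $1\le p<\infty$, or $X=c_0(\ZZ)$.

\emph{(a)} Every bilateral weighted shift on $X$ has a non-trivial closed hyperinvariant subspace.

\emph{(b)} If $\mu$ is a weight with $0<\inf_k|\mu_{k-1}/\mu_k|\le\sup_k|\mu_{k-1}/\mu_k|<\infty$, then $X_\mu$ has a non-trivial closed subspace that is invariant under all translations.
\end{corollary}

For linear dynamics the theorem has the following consequence.

\begin{corollary}
In the setting of Theorem \ref{t-main} there is a non-zero vector that is not cyclic for any operator that commutes with $B_\lambda$. In particular, for no such operator are all non-zero vectors hypercyclic.
\end{corollary}

Indeed, any non-zero vector in a non-trivial closed hyperinvariant subspace will do. The corollary covers, for example, the tridiagonal operator $B_\lambda+B_\lambda^{-1}$ for an invertible bilateral shift, which is triangular in neither direction.

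\section{Particular shifts on $\ZZ$}\label{s-particular}

\subsection{Slowly decreasing weights}
Every weighted backward shift on a sequence space $X$ over $\ZZ$ leaves invariant the \emph{standard subspaces}
\[
\{0\},\qquad X,\qquad X_j=\{f\in X:f(k)=0\text{ for all }k>j\},\ j\in\ZZ .
\]
Domar \cite{Dom81} proved that there are bilateral weighted shifts on the complex space $\ell^2(\ZZ)$ that have no other closed invariant subspaces. These shifts are \emph{unicellular}, that is, their closed invariant subspaces are totally ordered by inclusion. Theorem \ref{t-pairs} shows that this requires some of the weights to be rather small, however irregular they may be.

\begin{theorem}
Let $X=\ell^p(\ZZ)$, $1\le p<\infty$, or $X=c_0(\ZZ)$. Let $\lambda$ be a bounded weight such that $\inf_k|\lambda_k|(1+|k|)^a>0$ for some $a\in[0,1)$. Then $B_\lambda$ has a closed invariant subspace that is not standard, and $B_\lambda$ is not unicellular.
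\end{theorem}

\begin{proof}
By conjugacy we may consider $B$ on $X_\mu$, where $\mu$ is positive with $\mu_{k-1}/\mu_k=|\lambda_k|$; note that $X_\mu$ only depends on $|\mu|$. We use the notation $X_j$ for the standard subspaces of $X_\mu$. Choose $m$ with $(1-a)m\ge1$, let $f$ and $g$ be given by Theorem \ref{t-pairs}, and set
\[
x(k)=f(k-m),\qquad y(k)=g(k+m).
\]
By \eqref{eq-ratio}, the quotients $\mu_k/\mu_{k-m}$ and $\mu_{k+m}/\mu_k$ are $O((1+|k|)^{am})$. As $am\le m-1$, (ii) and the Cauchy--Schwarz inequality yield $x\in\ell^1(\ZZ,\mu)$ and $y\in\ell^1(\ZZ,1/\mu)$. Thus $x\in X_\mu$, and $y$ defines a continuous functional on $X_\mu$. Since $2ma<2m$, (iii) gives
\[
\sum_k(B^nx)(k)\,y(k)=\sum_jf(j+n-2m)g(j)=0,\quad n\ge0 .
\]

Let $E$ be the closed linear span of the orbit of $x$, so that $y$ annihilates $E$. By (i), $x$ has a non-zero coordinate in $\{0,\ldots,2m\}$ and $y$ has one in $\{-2m,\ldots,0\}$. Therefore $E\not\subset X_{-1}$ and $E\not\supset X_0$, and $E$ is not standard. If $B$ were unicellular we would have $X_{-1}\subsetneq E\subsetneq X_0$. This is impossible because $X_{-1}$ has codimension one in $X_0$.
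\end{proof}

\subsection{Shifts on Fr\'echet spaces}
Much of \cite{GrPa23} is set in Fr\'echet sequence spaces in which the $e_v$ form an unconditional basis. Theorem \ref{t-main} does not extend that far, as a routine consequence of Domar's result shows.

\begin{example}
There is a Fr\'echet sequence space $Y$ over $\ZZ$, with $(e_k)_k$ as an unconditional basis, on which $B$ is an invertible operator without a non-trivial closed hyperinvariant subspace.

Let $\mu$ be a positive weight such that $B$ is an operator on the complex space $\ell^2(\ZZ,\mu)$ whose closed invariant subspaces are all standard \cite{Dom81}. For $n\ge0$ let $H_n=\ell^2(\ZZ,(\mu_{k+n})_k)$. By translation, $B$ has only standard closed invariant subspaces on each $H_n$. The spaces $H_n$ decrease, with continuous inclusions. Their intersection $Y$ is a Fr\'echet space in which $(e_k)_k$ is an unconditional basis, and $B$ and $B^{-1}$ are operators on $Y$.

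Let $E\ne\{0\}$ be a closed subspace of $Y$ that is invariant under $B$ and $B^{-1}$. It contains, for every $j$, a sequence with a non-zero coordinate beyond $j$. The closure of $E$ in $H_n$ is standard, so it must be $H_n$. As this holds for all $n$, $E$ is dense in $Y$, and hence $E=Y$.
\end{example}

\section{Appendix: Translations on groups}

The translation invariant subspace problem can also be posed for $L^p(\RR,w)$, for weighted spaces over $\ZZ^d$, and over any locally compact group $\Gamma$. All these versions follow from Theorem \ref{t-pairs}. We write $|E|$ for the left Haar measure of $E\subset\Gamma$, and $L^p(\Gamma,w)=\{u:uw\in L^p(\Gamma)\}$.

\begin{theorem}
Let $\Gamma\ne\{1\}$ be a locally compact group and $1\le p<\infty$. Let $w:\Gamma\to(0,\infty)$ be continuous, and suppose that
\[
\sup_{s\in K}\,\sup_{x\in\Gamma}\frac{w(sx)}{w(x)}<\infty
\]
for each compact set $K\subset\Gamma$. Then $L^p(\Gamma,w)$ has a non-trivial closed subspace that is invariant under all left translations.
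\end{theorem}

\begin{proof}
The hypothesis makes every left translation bounded. Fix $\gamma\ne1$ in $\Gamma$. By Weil's lemma \cite[Theorem 9.1]{HeRo79}, the subgroup generated by $\gamma$ either has a compact closure $H$, or it is discrete and infinite.

In the first case, the functions $u\in L^p(\Gamma,w)$ with $u(x\gamma)=u(x)$ a.e.\ form a closed subspace that is invariant under left translations. If $U$ is a compact neighbourhood of $1$ that is disjoint from $U\gamma$, then this subspace contains $\chi_{UH}$ but not $\chi_U$.

In the second case, choose a compact neighbourhood $U$ of $1$ such that the sets $U\gamma^k$, $k\in\ZZ$, are pairwise disjoint. Let $\delta>0$ be such that $|E\gamma|=\delta|E|$ for all Borel sets $E$. On $U\gamma^k$ the function $w$ is comparable to $w(\gamma^k)$, uniformly in $k$. The weight $\mu_k=w(\gamma^k)\delta^{k/p}$ satisfies \eqref{eq-ratio} with $a=0$. Let $f$ and $g$ be given by Theorem \ref{t-pairs} with $m=1$, and put
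\[
u=\sum_kf(k)\chi_{U\gamma^k},\qquad v=\sum_jg(j)\delta^{-j}\chi_{U\gamma^j}.
\]
With $p^*$ the conjugate exponent, the norm of $\chi_{U\gamma^k}$ in $L^p(\Gamma,w)$ is $O(\mu_k)$, and that of $\delta^{-j}\chi_{U\gamma^j}$ in $L^{p^*}(\Gamma,1/w)$ is $O(1/\mu_j)$. By (ii), the two series converge absolutely in these spaces, and by (i) their sums are non-zero. For each $s\in\Gamma$ we then have, with absolute convergence,
\begin{align*}
\int_\Gamma u(s^{-1}x)v(x)\,dx&=\sum_{j,k}f(k)g(j)\delta^{-j}\,|sU\gamma^k\cap U\gamma^j|\\
&=\sum_{n}|sU\gamma^n\cap U|\sum_jf(j+n)g(j)=0 .
\end{align*}
The closed linear span of the left translates of $u$ is thus non-trivial.
\end{proof}

\end{document}
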